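# A Kakutani class, and a generic transformation, with no smooth model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an ergodic automorphism of zero entropy such that no member of its Kakutani class is a factor of a $C^{1+\alpha}$ map of a compact manifold with an absolutely continuous invariant probability. We show that a generic automorphism is not such a factor, and that there are K-automorphisms of every finite positive entropy that are not such factors. This answers three realization questions of Rodriguez Hertz in every regularity $C^{1+\alpha}$. The zero-entropy results fail for $C^1$ maps.

## 1. Introduction

The smooth realization problem goes back to von Neumann. It asks whether every ergodic automorphism of finite entropy is isomorphic to a volume-preserving diffeomorphism of a compact manifold [FK, Problem 7.7]. Foreman and Weiss [FW] require only that the invariant measure be equivalent to volume. If singular measures are allowed, the answer is yes, by Lind and Thouvenot [LT].

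The best previous negative result is due to OpenAI [OAI]: some ergodic zero-entropy automorphism is not isomorphic to any $C^\infty$ diffeomorphism preserving a smooth positive density. That paper explicitly does not claim the Foreman–Weiss version.

Two ergodic automorphisms are *Kakutani equivalent* if they have isomorphic induced maps. The theorem of [OAI] does not decide the following questions of Rodriguez Hertz [B+, §5.1].

1. Is every finite-entropy automorphism Kakutani equivalent to a volume-preserving diffeomorphism?
2. Can every finite-entropy K-automorphism be realized?
3. If a system is realizable up to Kakutani equivalence, is it realizable up to isomorphism?

The first two are posed there for tori, with a Borel choice of model. We answer all three negatively, on arbitrary compact manifolds and with no Borel requirement.

A **smooth system** $(M,f,\mu)$ consists of a compact manifold $M$, possibly with boundary, a map $f:M\to M$ of class $C^{1+\alpha}$ for some $\alpha\in(0,1]$, and an invariant probability $\mu$ absolutely continuous with respect to volume. We assume neither invertibility nor ergodicity. Factor maps are merely measurable. We write $\sigma$ for the shift.

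**Theorem A.** There is a nonempty subshift $X\subset\{0,1\}^{\mathbb Z}$ of zero topological entropy with the following property. Let $(M,f,\mu)$ be a smooth system, $\pi:M\to X$ measurable, and $\tau:M\to\mathbb Z_{\ge0}$ integrable. If
$$\pi(fz)=\sigma^{\tau(z)}\pi(z)\quad\text{a.e.},\tag{1}$$
then $\tau=0$ a.e.

**Corollary B.** Give $X$ any ergodic measure.

(a) No automorphism Kakutani equivalent to $X$, or to an ergodic extension of $X$, is a factor of a smooth system.

(b) For every $h\in(0,\infty)$, some K-automorphism of entropy $h$ is not a factor of any smooth system.

**Theorem C.** In the weak topology, a generic automorphism of $([0,1],\mathrm{Leb})$ is not a factor of any smooth system.

A generic automorphism has rank one, and is therefore Kakutani equivalent to an irrational rotation [ORW]. So Theorem C answers question 3.

The Hölder condition cannot be dropped from Theorem A or Theorem C.

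**Proposition D.** Every ergodic zero-entropy automorphism is a factor of a $C^1$ interval map with an absolutely continuous invariant probability.

We do not settle the case of $C^1$ diffeomorphisms.

**Method.** Like Algom and Wang [AW], we use the fact that zero entropy imposes no rate. Their skew product $(y,z)\mapsto(\sigma y,\sigma^{y_1}z)$ reads arbitrary data at speed $1/q$, and has zero entropy as long as $q\to\infty$, however slowly. They write the Liouville function on two parallel tapes to defeat any prescribed rate in Sarnak's conjecture. We write random lookup tables on many parallel tapes, and hold each speed for a number of scales chosen after $q$.

Small random networks cannot imitate these tables (§3). A smooth system can be imitated by small networks, apart from failures whose total cost over all scales is bounded (§4). A sufficiently slow decrease in speed exceeds this bound (§5).

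The strategy of opposing a summable smooth estimate to a hierarchical symbolic system also underlies [OAI]. The estimate there splices the past of one orbit to the future of another. Ours concerns stability under noise, and we use no result of [OAI].

## 2. Hard measures

Words are finite and binary, and subwords are contiguous. Let $d$ be either the *edit distance* (the least number of insertions and deletions) or the *Hamming distance* (infinite for words of different lengths). Sections 2 and 3 apply to either choice.

In both cases $\bigl||y|-|v|\bigr|\le d(y,v)$. Moreover, if $v=v_1\cdots v_m$ and $d(y,v)<\infty$, there is a splitting $y=y_1\cdots y_m$ with $\sum_i d(y_i,v_i)\le d(y,v)$.

Let $v$ be a concatenation of blocks of length $L$. A word $y$ **$L$-imitates** $v$ if $|y|\le L^2$ and each of these blocks is within distance $L/200$ of some subword of $y$. It $L$-imitates a set of words if it $L$-imitates some member.

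A **network of size at most $N$** consists of:

- a directed graph on at most $N$ vertices, with loops allowed and every vertex having an outgoing edge;
- a word of length at most $N$ labelling each vertex;
- a running time $n\le N$.

Start simple random walk at a uniformly random vertex. The **output** $Y$ is the concatenation of the labels at times $0,\dots,n-1$. Up to isomorphism there are at most $2^{5N^2}$ such networks.

**Definition.** Let $r$ be a positive integer. A shift-invariant probability $\mathbf m$ on $\{0,1\}^{\mathbb Z}$ is **$r$-hard** if there are integers $t\ge r$ and $L_1$, and a real $\varepsilon>0$, with the following two properties. Put $J=4^t$ and $L_a=J^{a-1}L_1$.

First,
$$\varepsilon Jt\ge r,\qquad L_1\ge\max(J,\varepsilon^{-2}).\tag{2}$$

Second, let $1\le a\le J$, $1\le u\le t$ and $L=L_a$. For every network of size at most $2^{\varepsilon2^uL/4}$, there is a finite family $(O_w)$ of sets of words of length $2^uL$ such that
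$$\mathbf m\Bigl\{x:\ x_{[0,2^{u+1}L)}\text{ has a subword in }\bigcup_wO_w\Bigr\}>1-\frac1r,\tag{H1}$$
$$\sum_w\Pr(Y\ L\text{-imitates }O_w)\le\frac1r.\tag{H2}$$

For fixed parameters and families, these are finitely many strict inequalities on measures of clopen sets. Hence the $r$-hard measures form a weak* open set of invariant measures.

## 3. Writing the tapes

A set $V\subset\{0,1\}^\ell$ is **$\delta$-sparse** if every word is within distance $\delta\ell$ of at most $\ell$ members of $V$. We begin with a standard random-coding argument.

**Lemma 1.** Let $\delta,\gamma\in(0,1)$ and $m\ge2$. Let $V\subset\{0,1\}^\ell$ be $\delta$-sparse, and let $\lambda:V\to\Sigma$ be a map to a finite set with $|\Sigma|^{\gamma/2}\ge18\ell^2$. For a word $y$, put
$$\mathcal B(y)=\{(\lambda v_1,\dots,\lambda v_m):\ v_i\in V,\ d(y,v_1\cdots v_m)\le(1-\gamma)\delta m\ell\}.$$
For every positive integer $N\le|\Sigma|^{\gamma m/4}$, there is $\mathcal C\subset\Sigma^m$ with $|\mathcal C|=N$ and $|\mathcal C\cap\mathcal B(y)|\le m\ell$ for all $y$.

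*Proof.* Only words with $|y|\le2m\ell$ matter. Such a word has at most $\binom{|y|+m}{m}\le(9\ell)^m$ splittings into $m$ pieces. In a splitting that witnesses membership in $\mathcal B(y)$, at least $\gamma m$ indices satisfy $d(y_i,v_i)\le\delta\ell$. Choosing the splitting, these indices, and the letters gives
$$|\mathcal B(y)|\le(9\ell)^m2^m\ell^m|\Sigma|^{(1-\gamma)m}\le|\Sigma|^{(1-\gamma/2)m}.$$
A uniformly random $N$-set contains at least $m\ell$ members of $\mathcal B(y)$ with probability at most
$$\bigl(N|\mathcal B(y)|/|\Sigma|^m\bigr)^{m\ell}\le4^{-m^2\ell}.$$
There are fewer than $2^{2m\ell+1}$ relevant words $y$, so a union bound finishes the proof. ∎

**Proposition 2.** For positive integers $q,r$ there is $\ell_0(q,r)$ with the following property. Let $\ell\ge\ell_0$, and let $V\subset\{0,1\}^\ell$ be $\frac1{100}$-sparse with $|V|\ge2^{\ell/q}$. Then there are a map $\lambda_0:V\to\Sigma$ with $|\Sigma|\ge2^{\sqrt\ell}$ and a periodic sequence $(V^{(i)})_{i\in\mathbb Z}$ of subsets of $V$ such that:

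- $\lambda_0$ maps each $V^{(i)}$ bijectively onto $\Sigma$;
- if $Z$ is the subshift of all shifts of concatenations $\cdots v_{-1}v_0v_1\cdots$ with $v_i\in V^{(i)}$, then every invariant probability on $Z$ is $r$-hard.

*Proof.* Set $t=32qr$ and $J=4^t$. Throughout, $\ell$ is large in terms of $q$ and $r$. Let $b$ be the largest multiple of $16$ with $b(J+1)\le\ell/q$. Then $b\ge\ell/(2qJ)\ge\sqrt\ell$.

Let $\Sigma=\{0,1\}^b$. After passing to a subset, identify $V$ with $\Sigma^{J+1}$. Call the coordinates $\lambda_0,\dots,\lambda_J$ *tracks*, and define $\lambda_0$ arbitrarily on the discarded words. Put $\varepsilon=b/(16\ell)$ and $L_a=J^a\ell$. Then (2) holds.

Fix $1\le a\le J$, and write $m=J^a$, $L=m\ell$ and $Q=2^{\varepsilon L}=|\Sigma|^{m/16}$. Since $\ell$ is large,
$$Q\ge L^{5\cdot2^t+2}.\tag{3}$$
Apply Lemma 1 to $\lambda_a$, with $\delta=1/100$ and $\gamma=1/2$, to obtain $W_0\subset\Sigma^m$ of size $Q^2$.

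For $w\in W_0^{2^u}$, let $O_w$ be the set of concatenations of $2^um$ words of $V$ whose track $a$ reads $w$. A word of length at most $L^2$ has at most $L^4$ nonempty subwords. Therefore
$$\text{each word }L\text{-imitates }O_w\text{ for at most }L^{5\cdot2^u}\text{ values of }w\in W_0^{2^u}.\tag{4}$$

*The tables.* For $u=1,\dots,t$ we construct $W_u\subset W_{u-1}\times W_{u-1}$ of size $Q^{2^u+1}$. Identify $W_{u-1}$ with $I\times\mathbb Z/Q\mathbb Z$, and put $A=|I|^2=Q^{2^u}$. For a uniformly random function $\varphi:I^2\to\mathbb Z/Q\mathbb Z$, set
$$W_u=\{((i,c),(i',c')):\ c+c'=\varphi(i,i')\}.$$
Thus $|W_u|=AQ$. All members of $W_{u-1}$ occur equally often as first halves of members of $W_u$, and equally often as second halves.

Fix a network of size at most $A^{1/4}=2^{\varepsilon2^uL/4}$, and let
$$B=\{w\in W_{u-1}^2:\ \Pr(Y\ L\text{-imitates }O_w)>1/(LAQ)\}.$$
This set does not depend on $\varphi$. By (3) and (4), $|B|\le AQ^2/L$.

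The variable $|B\cap W_u|/Q$ is a sum of $A$ independent variables with values in $[0,1]$, one for each $(i,i')$. Its mean is $|B|/Q^2\le A/L$. By Hoeffding's inequality,
$$|B\cap W_u|\le2|W_u|/L\tag{5}$$
fails with probability at most $e^{-2A/L^2}$. There are at most $2^{5\sqrt A}$ networks to consider, and $\sqrt A\ge Q\ge5L^2$. So we can fix $\varphi$ such that (5) holds for all of them.

*The tapes.* Let $(c^a_i)_{i\in\mathbb Z}\in\Sigma^{\mathbb Z}$ be the periodic sequence obtained by repeating a list of all members of $W_t$. Having done this for each $a$, put
$$V^{(i)}=\{v\in V:\ \lambda_a(v)=c^a_i\text{ for }1\le a\le J\}.$$
Track $0$ is unconstrained, so $\lambda_0:V^{(i)}\to\Sigma$ is a bijection.

Given $a$, $u$ and a network, take the family $(O_w)_{w\in W_u\setminus B}$. The sum in (H2) is at most $1/L\le1/r$.

All members of $W_u$ occur equally often among the aligned blocks of $c^a$. By (5), each $x\in Z$ therefore splits into blocks of length $2^uL$, of which a periodic set of density at least $1-2/L$ lies in $\bigcup_{w\in W_u\setminus B}O_w$. A window of length $2^{u+1}L$ contains the first block that starts in it. The ergodic theorem now gives (H1), since $2/L<1/r$. ∎

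## 4. Imitating smooth systems

Fix a smooth system. Embed $M$, or its double if it has boundary, as a closed submanifold $\hat M\subset\mathbb R^D$. Extend $f$ to a $C^{1+\alpha}$ map $\hat f:\hat M\to\mathbb R^D$. Let $P$ be the nearest-point projection onto $\hat M$. Fix a compactly supported $C^{1+\alpha}$ map $F:\mathbb R^D\to\mathbb R^D$ that equals $\hat f\circ P$ near $\hat M$.

In this section primes denote derivatives, norms are Euclidean, and $|S|$ is the Lebesgue measure of a set $S$. For $\mathbf x=(x_0,\dots,x_n)\in(\mathbb R^D)^{n+1}$, let
$$\Phi(\mathbf x)=(x_i-F(x_{i-1}))_{1\le i\le n}.$$
Write $\mathbf o(x)=(x,Fx,\dots,F^nx)$ and $\Gamma_n(x)=\Phi'(\mathbf o(x))$. Define
$$G(n,s)=\{z\in M:\ |\Gamma_n(z)^*w|\ge e^{-s}|w|\text{ for all }w\in\mathbb R^{Dn}\}.$$
On this set $\Gamma_n$ has a right inverse of norm at most $e^s$, which is the usual condition for shadowing. The next lemma is a finite-volume form of the log-Hölder continuity of the density of states [CS].

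**Lemma 3.** Let $\Lambda=1+\sup\|F'\|$. For every finite sequence of pairs $(n_j,s_j)$ with $n_j\in\mathbb N$, $s_1>0$ and $s_{j+1}\ge2s_j$,
$$\sum_j\frac{s_j}{n_j}\,\mu\bigl(M\setminus G(n_j,s_j)\bigr)\le2D\log(\sqrt2\Lambda).$$

*Proof.* Let $N$ be a common multiple of the $n_j$, and put $\Gamma=\Gamma_N(z)$. Its singular values $\zeta_1,\dots,\zeta_{DN}$ are at most $\Lambda$. Deleting the columns belonging to $x_0$ leaves a unitriangular matrix, so $\prod_i\zeta_i\ge1$ by Cauchy–Binet. Hence the numbers $h_i=\log(\sqrt2\Lambda/\zeta_i)$ are nonnegative and have sum at most $DN\log(\sqrt2\Lambda)$.

Let $b_j(z)$ count the integers $0\le k<N/n_j$ with $f^{kn_j}z\notin G(n_j,s_j)$. Each such $k$ gives a unit vector $w_k$, supported on the times $(kn_j,(k+1)n_j]$, with $|\Gamma^*w_k|<e^{-s_j}$. These vectors are orthonormal.

The vector $\Gamma^*w_k$ is supported on $[kn_j,(k+1)n_j]$, and each time belongs to at most two of these intervals. So $\Gamma^*$ has norm at most $\sqrt2e^{-s_j}$ on the span of the $w_k$. By the min–max principle, $h_i\ge s_j$ for at least $b_j(z)$ indices $i$. Thus
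$$\sum_js_jb_j(z)\le\sum_i\ \sum_{j:\,s_j\le h_i}s_j\le2\sum_ih_i\le2DN\log(\sqrt2\Lambda).$$
Integrate, use the invariance of $\mu$, and divide by $N$. ∎

Now let $K\subset M$ be a compact set on which the density of $\mu$ is bounded, and let $p$ be a locally constant map from $K$ to words. A walk with running time $n$ **follows** $z$ if its label at time $i$ is $p(f^iz)$ whenever $0\le i<n$ and $f^iz\in K$.

**Proposition 4.** There is a constant $C_0$ such that, whenever $s\ge\max(C_0,\log n)$, there is a network of size at most $e^{C_0s}$ and running time $n$ with the following properties. Each label is a value of $p$ or the one-letter word $0$. For every Borel set $E\subset K\cap G(n,s)$,
$$\mu(E)\le C_0\Pr(\text{the walk follows some }z\in E).$$

*Proof.* Constants below do not depend on $n$, $s$ or $E$, and $s$ is large.

*Step 1: thickening $E$.* Choose $\rho_0\in(0,1/2)$ so that $p$ agrees at any two points of $K$ within distance $4\rho_0$. Require also that $F=\hat f\circ P$ and $\|P'(x)-P'(Px)\|\le1/2$ on the $\rho_0$-neighbourhood of $\hat M$.

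Let $\tilde E$ be the set of $x$ in this neighbourhood with $Px\in E$. The density bound gives $\mu(E)\le C|\tilde E|$.

Let $x\in\tilde E$ and $z=Px$. Then $F^ix=f^iz$ for $i\ge1$. The map $P'(z)$ is the orthogonal projection onto $T_z\hat M$, and $P'(x)$ has image in that space. Hence $F'(x)=F'(z)B$, where $B=I+P'(x)-P'(z)$. It follows that
$$\Gamma_n(x)=\Gamma_n(z)\operatorname{diag}(B,I,\dots,I).$$
So the least singular value of $\Gamma_n(x)$ is at least $e^{-s}/2$.

*Step 2: comparison near one orbit.* For a cube $S\subset\mathbb R^{Dn}$ centred at $0$, define measures on $(\mathbb R^D)^{n+1}$ by
$$\nu_S(U)=\frac{|U\cap\Phi^{-1}S|}{|S|},\qquad\nu_0(U)=|\{x:\mathbf o(x)\in U\}|.$$
The map $\mathbf x\mapsto(x_0,\Phi(\mathbf x))$ is a volume-preserving diffeomorphism. Thus $\nu_S$ describes the noisy orbit $x_i=F(x_{i-1})+\xi_i$, with $x_0$ Lebesgue distributed and $\xi$ uniform in $S$. For open $U$, Fatou's lemma gives $\nu_0(U)\le\liminf\nu_S(U)$ as $S$ shrinks to $0$.

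Put $\rho=e^{-3s/\alpha}$. We claim that if $x\in\tilde E$, $\mathbf o=\mathbf o(x)$ and $S\subset B(0,\rho e^{-s}/8)$, then
$$\nu_0(B(\mathbf o,3\rho))\le4\cdot12^D\,\nu_S(B(\mathbf o,\rho)).\tag{6}$$

Write $\Gamma=\Gamma_n(x)$ and $\Gamma^+=\Gamma^*(\Gamma\Gamma^*)^{-1}$, so that $\|\Gamma^+\|\le2e^s$. Let $\Pi=I-\Gamma^+\Gamma$ be the orthogonal projection onto the $D$-dimensional space $\ker\Gamma$. Set
$$H(\mathbf x)=\Pi(\mathbf x-\mathbf o)+\Gamma^+\Phi(\mathbf x).$$
Then $H(\mathbf o)=0$, $\Gamma H=\Phi$ and $\Pi H(\mathbf x)=\Pi(\mathbf x-\mathbf o)$. On $B(\mathbf o,3\rho)$,
$$\|H'-I\|\le2e^s\max_i\|F'(x_i)-F'(F^ix)\|\le Ce^{-2s}\le\frac1{4D(n+1)}.$$
So $H$ is injective on this ball, with Jacobian in $[1/2,2]$. By the contraction principle, $H(B(\mathbf o,\rho))\supset B(0,\rho/2)$.

Let $\mathcal K_a$ be the ball of radius $a$ about $0$ in $\ker\Gamma$. The identities above give
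$$H(B(\mathbf o,3\rho)\cap\Phi^{-1}S)\subset\mathcal K_{3\rho}+\Gamma^+S,$$
$$H(B(\mathbf o,\rho)\cap\Phi^{-1}S)\supset\mathcal K_{\rho/4}+\Gamma^+S.$$
The volume of $\mathcal K_a+\Gamma^+S$ is $c_\Gamma a^D|S|$, where $c_\Gamma$ depends only on $\Gamma$. Therefore
$$\nu_S(B(\mathbf o,3\rho))\le2c_\Gamma(3\rho)^D,\qquad\nu_S(B(\mathbf o,\rho))\ge\tfrac12c_\Gamma(\rho/4)^D.$$
Shrinking $S$ in the first inequality proves (6).

*Step 3: covering.* Put $\eta=1/\lceil e^{3s}/\rho\rceil$ and $S=[-n\eta,n\eta]^{Dn}$. Since $n\le e^s$, this cube is small enough for (6). Fix a cube $\mathcal R\subset\mathbb R^D$ with integer vertices that contains the $2$-neighbourhood of $\hat M\cup F(\mathbb R^D)$.

Take a maximal $2\rho$-separated subset of $\mathbf o(\tilde E)$. The open balls of radius $3\rho$ about its points cover $\mathbf o(\tilde E)$, and those of radius $\rho$ are disjoint. Summing (6) gives
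$$\mu(E)\le C\Pr\bigl(|\mathbf x-\mathbf o(x)|<\rho\text{ for some }x\in\tilde E\bigr),\tag{7}$$
where $\mathbf x$ is the noisy orbit with $x_0$ uniform in $\mathcal R$.

*Step 4: the network.* The vertices are the grid cubes of side $\eta$ in $\mathcal R$. Fix an integer $k\ge\sqrt D\Lambda$. Join the cube with centre $c$ to every cube whose index differs by at most $n+k$, in each coordinate, from that of the cube containing $F(c)$. These cubes lie in $\mathcal R$.

Given $x_i$, the point $x_{i+1}$ lies in an out-neighbour of the cube of $x_i$. It lies in each one with probability at most $(2n)^{-D}$. So the probability of any itinerary for the noisy orbit is at most
$$\Bigl(\frac{2n+2k+1}{2n}\Bigr)^{Dn}\le e^{D(k+1)}$$
times its probability for the simple random walk.

Label a cube $p(z)$ if its centre is within $2\rho_0$ of some $z\in K$, and $0$ otherwise. This is well defined by the choice of $\rho_0$. Since $\rho+\sqrt D\eta\le\rho_0$, the itinerary in the event (7) follows $Px\in E$. Finally, the number of vertices, the label lengths and $n$ are all $e^{O(s)}$. ∎

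## 5. The obstruction

**Proposition 5.** Let $(M,f,\mu)$ be a smooth system. Suppose that $\pi:M\to\{0,1\}^{\mathbb Z}$ and an integrable $\tau:M\to\mathbb Z_{\ge0}$ satisfy (1), with $\int\tau\,d\mu>0$. Put
$$\mathbf m=\frac1{\int\tau\,d\mu}\int\sum_{0\le i<\tau(z)}\delta_{\sigma^i\pi(z)}\,d\mu(z).$$
Then $\mathbf m$ is shift-invariant, and for all large $r$ it is not $r$-hard for the edit distance. If $\tau\equiv1$, the same holds for the Hamming distance.

*Proof.* Invariance follows by telescoping, using (1). For a function $g$ on $M$, write $g_n=\sum_{i<n}g\circ f^i$.

*Step 1: choices independent of $r$.* Choose a positive integer $\kappa$ such that $\{\lim\tau_n/n>1/\kappa\}$ has positive measure. Condition $\mu$ on this invariant set, keeping $\mathbf m$ unchanged. We still have a smooth system. Moreover $\beta:=\mu(\tau\ge1)>0$, and for some constant $C_1$,
$$\pi_*(\mu|_{\{\tau\ge1\}})\le C_1\mathbf m.\tag{8}$$

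Let $p(z)=\pi(z)_{[0,\tau(z))}$. By (1), for almost every $z$,
$$\pi(z)_{[0,\infty)}=p(z)p(fz)p(f^2z)\cdots.\tag{9}$$

Put $\theta=1/(200(\kappa+3))$. We choose integers $T,N_0\ge1$ and a compact set $K$ such that:

- on $K$, the density of $\mu$ is bounded, $p$ is locally constant, $\tau\le T$, and (9) holds;
- $\tau_n\ge n/\kappa$ on $K$ for all $n\ge N_0$;
- the function $e=(\tau+T)\mathbf 1_{M\setminus K}$ satisfies $\int e\,d\mu\le\beta\theta/8$.

To do this, first choose $T$ so that $\int_{\tau>T}(\tau+T)\le2\int_{\tau>T}\tau$ is small. Then apply the theorems of Lusin and Egorov inside $\{\tau\le T\}$.

Let $C_0$ be given by Proposition 4 for $K$ and $p|_K$, and put $c=(\log2)/(4C_0)$. By the maximal ergodic theorem,
$$\Omega=\{\tau\ge1\}\cap\{\sup_ne_n/n\le\theta/2\}$$
has measure at least $3\beta/4$. Since $e\ge1$ off $K$, we have $\Omega\subset K$.

Suppose now that $\mathbf m$ is $r$-hard, where $r$ is large in terms of these choices. Let $t,J,\varepsilon,L_a$ be its parameters.

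*Step 2: most tracks avoid bursts of errors.* Put $R=\kappa2^{t+1}$. For large $r$ we have $R\le\beta J/4$. Define
$$\Omega_a=\{z\in\Omega:\ e_{L_a}(f^{kL_a}z)\le\theta L_a\text{ for }0\le k<R\},$$
$$U_a=\{\sup_{n\ge L_a}e_n/n>\theta\}.$$
The sets $U_1,\dots,U_{J+1}$ decrease.

Let $z\in\Omega$, $k<R$ and $n\ge L_{a+1}$. Then $kL_a\le n$, so $e_n(f^{kL_a}z)\le e_{2n}(z)\le\theta n$. Hence $f^{kL_a}z\notin U_{a+1}$. It follows that
$$\Omega\setminus\Omega_a\subset\bigcup_{k<R}f^{-kL_a}(U_a\setminus U_{a+1}).$$
Summing over $a$ gives
$$\sum_{a=1}^J\mu(\Omega_a)\ge\tfrac34\beta J-R\ge\tfrac12\beta J.\tag{10}$$

*Step 3: following implies imitating.* Fix $1\le a\le J$ and $1\le u\le t$. Put
$$L=L_a,\qquad n=n_{a,u}=\kappa2^{u+1}L,\qquad s=s_{a,u}=c\varepsilon2^uL.$$
By (2), for large $r$ we have $L\ge N_0$, $Tn\le L^2$, and $s\ge c\sqrt L\ge\max(C_0,\log n)$. Proposition 4 gives a network of size at most $\exp(C_0s)=2^{\varepsilon2^uL/4}$. Its output has length at most $L^2$.

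We claim that if the walk follows $z\in\Omega_a$, then $Y$ $L$-imitates every subword of $\pi(z)_{[0,2^{u+1}L)}$ of length $2^uL$.

Since $z\in K$, we have $\tau_n(z)\ge2^{u+1}L$. So it suffices to approximate each subword $v$ of length $L$ of $p(z)\cdots p(f^{n-1}z)$. Let $i\le i'$ be the times whose words contain the first and last letters of $v$.

Divide $[0,n)$ into cells $[kL,(k+1)L)$. Along the orbit of $z$, the sum of $e$ over each cell is at most $\theta L<L$. So every cell contains a time $j$ with $f^jz\in K$.

If $i'-i>(\kappa+2)L$, choose such a time $j\in(i,i+2L]$. The times in $[j,j+\kappa L)$ then lie strictly between $i$ and $i'$ and contribute at least $L$ letters. This is impossible, since $|v|=L$. Therefore $[i,i']$ meets at most $\kappa+3$ cells.

Form a subword of $Y$ from the labels at the times $j\in[i,i']$. If $f^jz\in K$, the label is $p(f^jz)$, and we keep the part belonging to $v$. Otherwise we keep the whole label, at an edit cost of at most $e(f^jz)$. The result is within distance $(\kappa+3)\theta L=L/200$ of $v$.

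If $\tau\equiv1$, all labels have length one, and the same bound holds for the Hamming distance. This proves the claim.

*Step 4: the contradiction.* Let $(O_w)$ be the family that hardness provides for this network. Put $E=\Omega_a\cap G(n,s)$. Let $E_w$ be the set of $z\in E$ for which $\pi(z)_{[0,2^{u+1}L)}$ has a subword in $O_w$.

By Proposition 4 and Step 3,
$$\mu(E_w)\le C_0\Pr(Y\ L\text{-imitates }O_w).$$
By (8) and (H1), $\mu(E\setminus\bigcup_wE_w)\le C_1/r$. With (H2), this gives $\mu(E)\le(C_0+C_1)/r\le\beta/4$. Hence
$$\mu(M\setminus G(n_{a,u},s_{a,u}))\ge\mu(\Omega_a)-\beta/4.$$
Since $s_{a,u}/n_{a,u}=c\varepsilon/(2\kappa)$, (10) and (2) yield
$$\sum_{a,u}\frac{s_{a,u}}{n_{a,u}}\,\mu(M\setminus G(n_{a,u},s_{a,u}))\ge\frac{c\beta}{8\kappa}\,\varepsilon Jt\ge\frac{c\beta}{8\kappa}\,r.$$
In lexicographic order, each $s_{a,u}$ is at least twice its predecessor. For large $r$ this contradicts Lemma 3. ∎

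## 6. Proofs of the main results

### Proof of Theorem A

Use the edit distance. Set $\gamma_r=2^{-r-1}$, $\delta_1=1/50$ and $\delta_{r+1}=(1-\gamma_r)\delta_r$. Then $\delta_r\ge1/100$ for all $r$. We construct $\delta_r$-sparse sets $V_r\subset\{0,1\}^{\ell_r}$ of size $2^{\ell_r/q_r}$, with
$$\ell_r\ge\ell_0(q_r,r),\qquad2^{\gamma_r\sqrt{\ell_r}/2}\ge18\ell_r^2.\tag{11}$$

Take $q_1=2$, and let $\ell=\ell_1$ be a large multiple of $50$. A word of length $\ell$ is within distance $\ell/25$ of at most $\binom{\ell}{\ell/50}^22^{\ell/50}\le2^{\ell/2}$ words of that length. A greedy choice gives $2^{\ell/2}$ words at mutual distances greater than $\ell/25$. They form $V_1$.

Given $V_r$, apply Proposition 2 with $(q_r,r)$ to obtain $\lambda_0$, $(V^{(i)})$ and a subshift $Z_r$. Put $q_{r+1}=4\ell_r/\gamma_r$. Choose a common multiple $m$ of $q_{r+1}$ and the period of $(V^{(i)})$, so large that $\ell_{r+1}=m\ell_r$ satisfies (11) at stage $r+1$.

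Lemma 1, applied to $\lambda_0$ with $\delta_r$ and $\gamma_r$, gives a code $\mathcal C$ of size $2^{\gamma_rm/4}=2^{\ell_{r+1}/q_{r+1}}$. Then
$$V_{r+1}=\{v_0\cdots v_{m-1}:\ v_i\in V^{(i)},\ (\lambda_0v_i)_i\in\mathcal C\}$$
has the required size and is $\delta_{r+1}$-sparse.

Every bi-infinite concatenation of words of $V_{r+1}$ lies in $Z_r$, so $Z_{r+1}\subset Z_r$. Let $X=\bigcap_rZ_r$. This is a nonempty subshift. Its entropy is at most $(\log2)/q_r$ for every $r$, and hence is zero. Every invariant probability on $X$ is $r$-hard for every $r$, so Proposition 5 proves the theorem. ∎

### Proof of Corollary B

The relation (1) passes from a factor to its extensions. So it suffices to establish it, with a nonzero integrable $\tau$, for each system in question.

(a) Let $R$ be an ergodic extension of $X$, and let $\iota:A\to B$ be an isomorphism of induced maps $S_A\cong R_B$. Put $\psi(y)=\iota(S^ky)$, where $k\ge0$ is least with $S^ky\in A$. Then $\psi(Sy)=R^{\tau(y)}\psi(y)$, where $\tau=0$ off $A$, and $\tau(y)$ is the return time of $\iota(y)$ to $B$ for $y\in A$. By Kac's lemma, $\tau$ is integrable. Compose $\psi$ with the factor map onto $X$.

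(b) The product of $X$ with a fair coin-tossing shift is ergodic and has finite positive entropy. Ornstein and Smorodinsky [OS] proved that every ergodic flow of positive entropy has a time change that is a K-flow. So some special flow over this product, with integrable roof, is a K-flow. By Abramov's formulas, its time-$t$ maps, $t>0$, are K-automorphisms of all entropies in $(0,\infty)$.

For the time-$t$ map, let $\pi$ be the $X$-coordinate of the base point, and let $\tau$ count the crossings of the base during $(0,t]$. Then (1) holds. The mean of $\tau$ is $t$ divided by the mean of the roof, which is finite and positive. ∎

### Proof of Theorem C

Use the Hamming distance. Let $\chi=\mathbf 1_{[0,1/2)}$, and let $\mathbf m_T$ be the law of $(\chi(T^ix))_{i\in\mathbb Z}$. It depends continuously on $T$, so
$$\mathcal U_r=\{T:\mathbf m_T\text{ is }r\text{-hard}\}$$
is open. By Proposition 5 with $\tau\equiv1$, no member of $\bigcap_r\mathcal U_r$ is a factor of a smooth system. It remains to prove that $\mathcal U_r$ is dense.

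The weak topology is that of convergence in measure. Every automorphism is a limit of cyclic permutations of the dyadic intervals of length $1/h$, with $h\to\infty$ [Ha]. Let $T$ be such a permutation, visiting $I_0,\dots,I_{h-1}$ in order. It suffices to find $\tilde T\in\mathcal U_r$ with $|\tilde T-T|\le1/h$ outside a set of measure $1/h$.

Let $B_0$ be the word of values of $\chi$ on $I_0,\dots,I_{h-1}$. It has equally many zeros and ones, so its mean distance to its cyclic shifts is $h/2$. Choose a cyclic shift $B_1$, starting at $I_j$, with $d(B_0,B_1)\ge h/2$.

For large $m$, a greedy choice gives at least $2^{m/10}$ words $c\in\{0,1\}^m$ at mutual distances at least $m/4$. The corresponding words $B_{c_1}\cdots B_{c_m}$ have length $\ell=mh$ and mutual distances at least $\ell/8$. So Proposition 2 applies with $q=10h$, once $m$ is large. Its subshift contains a periodic point with repeating block $B_{a_1}\cdots B_{a_N}$, for some $a_1,\dots,a_N\in\{0,1\}$.

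Cut each $I_i$ into $N$ equal pieces. Let $\tilde T$ permute the $hN$ pieces cyclically by translations, in $N$ rounds. Round $k$ visits the $k$th pieces of all the $I_i$ in their cyclic order. It starts at $I_0$ if $a_k=0$, and at $I_j$ if $a_k=1$.

Then $\mathbf m_{\tilde T}$ is carried by the periodic orbit above, so $\tilde T\in\mathcal U_r$. Except on the last piece of each round, $\tilde Tx$ and $Tx$ lie in the same $I_i$. These last pieces have total measure $1/h$. ∎

## 7. Sharpness: proof of Proposition D

We combine the noisy prediction idea of Kalikow, Katznelson and Weiss [KKW] with Bowen's fat Cantor sets [Bo]. By Krieger's generator theorem, represent the inverse of the given automorphism by a stationary zero-entropy process $x_n\in\{\pm1\}$.

*Prediction.* Take fair bits $a_n$ and uniform variables $U_n\in[-1,1]$, independent of each other and of $x$. Put
$$j(n)=\min\{j\ge1:a_{n-j}=1\},\qquad z^j_n=\mathbf 1_{\{j(n)=j\}}\operatorname{sgn}(2^{-j}x_n-U_n).$$
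Since $x$ has zero entropy, conditioning on $x$ does not change the entropy rate of $z^j$. So $z^j_{(-j,0]}$ is conditionally independent of $x$ given $z^j_{\le-j}$. Therefore
$$\mathbb E[z^j_0\mid z^j_{\le-j}]=\mathbb E[z^j_0\mid z^j_{\le-j},x]=4^{-j}x_0.$$
Thus the past of $z^j$ determines $x_0$. Starting from $\epsilon_1=1/2$, choose integers $N_j\ge1$ and $\{\pm1\}$-valued functions $\psi_j$ with
$$\Pr\bigl(\psi_j(z^{j+1}_{[-N_j,0)})\ne x_0\bigr)\le\epsilon_j/2,\qquad\epsilon_{j+1}=\epsilon_j/(2N_j).$$

*A continuous transition kernel.* For a sequence of symbols $(a_n,b_n)\in\{0,1\}\times\{\pm1\}$, let
$$\Psi_j(n)=\psi_j\bigl((\mathbf 1_{\{j(i)=j+1\}}b_i)_{n-N_j\le i<n}\bigr).$$
This depends on finitely many symbols before time $n$. Define a kernel $g$ as follows. Given the past, $a_0$ is a fair bit, and $b_0$ is an independent sign with mean $2^{-j(0)}\Psi_{j(0)}(0)$. The mean is $0$ if $j(0)=\infty$. Then $g$ is continuous and takes values in $[1/8,3/8]$.

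Fix $N$. At times with $j(n)>N$, put $b_n=\operatorname{sgn}(2^{-j(n)}x_n-U_n)$. Then, successively for $j=N,\dots,1$, put $b_n=\operatorname{sgn}(2^{-j}\Psi_j(n)-U_n)$ at times with $j(n)=j$. Downward induction gives
$$\Pr(\Psi_j(0)\ne x_0)\le\epsilon_j/2+N_j\epsilon_{j+1}=\epsilon_j\qquad(j\le N).$$
The transition probabilities of $(a,b)$ are within $2^{-N}$ of $g$.

Take a weak limit point of the stationary laws of $(x,a,b)$ as $N\to\infty$. In the limit, $(a,b)$ has transition kernel $g$, and $\Psi_j(0)\to x_0$ in probability. So the past of $(a,b)$ determines $x_{\le0}$, and hence all of $x$.

Let $\nu$ be the law of this past, read backwards as a one-sided sequence $\omega$. The shift on $\nu$ has the given automorphism as a factor. Also $\nu$ is nonatomic, and $\nu(cA)=\int_Ag(c\mid\omega)\,d\nu(\omega)$ for every symbol $c$ and Borel set $A$.

*The interval map.* Order sequences lexicographically and set
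$$\iota(\omega)=\nu\{\omega'<\omega\}+\sum_{w:\ \max[w]<\omega}|w|^{-2}\nu[w],$$
where $[w]$ ranges over cylinders of positive length. The map $\iota$ is continuous and strictly increasing. Since $\iota(\omega')-\iota(\omega)\ge\nu[\omega,\omega']$ for $\omega<\omega'$, we have $\iota_*\nu\le\mathrm{Leb}$.

Suppose that $\omega<\omega'$ share a prefix of length $k$. Every $w$ contributing to $\iota(\omega')-\iota(\omega)$ extends that prefix. Comparing the terms for $w$ and $cw$ gives
$$\frac{\iota(c\omega')-\iota(c\omega)}{\iota(\omega')-\iota(\omega)}=g(c\mid\omega)+o(1)$$
uniformly as $k\to\infty$. Since $g\ge1/8$, Whitney's extension theorem extends $\iota\sigma\iota^{-1}$ to a compactly supported $C^1$ function on $\mathbb R$. This function maps a large interval into itself and preserves $\iota_*\nu$. ∎
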